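\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\A{\mathcal A}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\H{\mathcal H}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\Lip{\operatorname{Lip}}

\title{The size of removable singularities for bounded and H\"older continuous quasiregular mappings in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that closed sets of Hausdorff dimension less than $n/(K^{1/(n-1)}+n)$ are removable for bounded $K$-quasiregular mappings in $\R^n$. For large $K$, this is sharp up to the additive constant in the denominator. We also find the exact order of the dependence on $K$ for H\"older continuous mappings, and the critical exponent for bounded mappings of subexponentially integrable distortion.
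\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\geq2$. For $\alpha\in(0,1)$ we write $f\in\Lip_\alpha(\Omega)$ if $f:\Omega\to\R^n$ satisfies
$$|f(x)-f(y)|\leq C\,|x-y|^\alpha,$$
and $\Lip_0(\Omega)$ stands for the bounded mappings. A continuous mapping $f\in W^{1,n}_{loc}$ is \emph{$K$-quasiregular} if at almost every point either $Df=0$, or the Jacobian $Jf$ is positive and the outer and inner dilatations
$$K_O=\frac{\lambda_1^n}{Jf},\qquad K_I=\frac{Jf}{\lambda_n^n}$$
are at most $K$. Here $\lambda_1\geq\dots\geq\lambda_n$ are the singular values of $Df$. The linear dilatation $H=\lambda_1/\lambda_n$ satisfies
\begin{equation}\label{dil}
K_I^{1/(n-1)}\leq H\leq K_O\leq K_I^{n-1}.
\end{equation}
A relatively closed set $E\subset\Omega$ is \emph{removable} for $K$-quasiregular mappings in $\Lip_\alpha$ if each $f\in\Lip_\alpha(\Omega)$ which is $K$-quasiregular in $\Omega\setminus E$ agrees there with a $K$-quasiregular mapping of $\Omega$. The \emph{critical dimension} $d(n,K,\alpha)$ is the largest $d$ such that $\dim E<d$ implies removability.

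In the plane this number is known. For analytic functions it is $1+\alpha$, by the theorems of Painlev\'e and Dolzhenko \cite{Do}. Astala \cite{A} proved that $d(2,K,0)=\frac2{K+1}$ (see \cite{ACMOU} for the endpoint), and Clop \cite{C1,C2} that $d(2,K,\alpha)=\frac{2(1+\alpha K)}{K+1}$ (see also \cite{CU}). These proofs rest on the Sto\"\i low factorization, and so, as noted in \cite{C1}, they do not apply when $n>2$.

In space, Koskela and Martio \cite{KM} and Kilpel\"ainen and Zhong \cite{KZ} obtained the lower bounds $\min\{1,n\alpha\}$ and $(n-1)\alpha$, respectively. That $d(n,K,0)>0$ is due to Iwaniec and Martin \cite{IM} for even $n$, and to Iwaniec \cite{I} in general. Their estimates involve norms of singular integral operators, and to our knowledge this approach gives no more than the order $1/K$ for large $K$. The norm of the planar Beurling transform has recently been found in \cite{AAB}, where consequences in even dimensions are announced. In the opposite direction, Rickman \cite{Ri} showed that $d(3,K,0)\to0$ as $K\to\infty$. Iwaniec and Martin \cite{IM}, who work with the linear dilatation, conjectured that sets of zero $\frac n{H+1}$-dimensional measure are removable for bounded mappings.

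Our aim is to determine how the critical dimension depends on $K$. Put $\kappa=K^{1/(n-1)}$. We prove that
\begin{equation}\label{main}
\frac{n(1+\alpha\kappa)}{\kappa+n}\ \leq\ d(n,K,\alpha)\ \leq\ \frac{n(1+\alpha\kappa)}{\kappa+1},
\end{equation}
the first inequality for every $K\geq1$ and the second for $K\geq K_0(n)$. In particular,
$$d(n,K,0)\sim n\,K^{-1/(n-1)}\qquad\text{as }K\to\infty.$$
In $\R^3$, for instance, the critical dimension for bounded mappings lies between $3/(\sqrt K+3)$ and $3/(\sqrt K+1)$ when $K$ is large. The lower bound uses only the inner dilatation. By (\ref{dil}), it therefore shows that sets of dimension less than $\frac n{H+n}$ are removable, which is the conjecture of Iwaniec and Martin up to the additive constant, in every dimension. The left side of (\ref{main}) exceeds $n\alpha$ only when $\alpha<1/n$, and we complement it with
\begin{equation}\label{order}
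c(n)\,\frac{1-\alpha}{\kappa}\ \leq\ d(n,K,\alpha)-n\alpha\ \leq\ n\,\frac{1-\alpha}{\kappa+1},\qquad 0\leq\alpha<1,
\end{equation}
again with $K\geq K_0(n)$ on the right. These are Theorems \ref{sharp}, \ref{allalpha} and \ref{examples}. We do not prove the conjecture itself: we have not been able to replace $\kappa+n$ by $\kappa+1$, and for $n=2$ our lower bounds are weaker than the known ones.

The proof of Theorem \ref{sharp} uses no singular integrals. We surround $E$ by balls which grow, and merge when they touch. This device goes back to Cartan's lemma, and we borrow it from the work of Jerrard \cite{J} and Sandier \cite{S} on Ginzburg--Landau vortices. On each sphere we apply the isoperimetric inequality, as in the classical proofs of H\"older continuity \cite{Re}. The outcome is a weighted estimate for Jacobians which retains the isoperimetric constant, with a weight that is small near all of $E$. Separating annuli were used earlier, for regular Cantor sets, by J\"arvi and Vuorinen \cite{JV} and by Rajala \cite{Ra}.

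The same estimate applies when the dilatation is unbounded, and then the additive constant no longer matters. Recall that $f\in W^{1,1}_{loc}$ has \emph{finite distortion} if $Jf\in L^1_{loc}$ and, almost everywhere, either $Df=0$ or $Jf>0$. Removability for bounded mappings of this kind was studied in \cite{AIKM,FKZ,KR,Ra}. We show that if $\exp(pK_I^{1/(n-1)})$ is integrable, then the critical exponent in the scale of gauges $(\log\frac1r)^{-s}$ is exactly $s=p$, and we obtain the corresponding result for subexponential classes (Theorem \ref{finite} and Corollary \ref{logs}).

\section{Sufficient conditions for removability}

We write $n'=\frac n{n-1}$, and $\omega_n$ for the volume of the unit ball. The operator norm of a matrix $A$ is $|A|$, its matrix of cofactors is $A^\#$, and $D^\#f=(Df)^\#$. The ball $tB$ has the center of $B$ and $t$ times its radius. For a mapping of finite distortion we set $\kappa_f=K_I^{1/(n-1)}$, with $\kappa_f=1$ where $Df=0$. Then
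$$|D^\#f|^{n'}=\kappa_f\,Jf .$$
Let $\F(U)$ be the class of locally bounded $f\in W^{1,n-1}_{loc}(U,\R^n)$ such that $Jf\in L^1_{loc}(U)$ and
\begin{equation}\label{parts}
\int\varphi\,Jf=-\frac1n\int\langle f,D^\#f\,\nabla\varphi\rangle
\end{equation}
for all Lipschitz $\varphi$ with compact support in $U$. It contains the locally bounded mappings in $W^{1,n}_{loc}$, and in particular the quasiregular ones.

We need four lemmas. The first is a well known form of the isoperimetric inequality.

\begin{lem}\label{iso}
Let $h\in\F(\R^n)$ and $z\in\R^n$. For almost every $r>0$, and for every $r$ if $h$ is smooth, the ball $B=B(z,r)$ satisfies
$$\left|\fint_BJh\right|\leq\left(\fint_{\partial B}|D^\#h|\right)^{n'}.$$
\end{lem}

\begin{proof}
Let $h$ be smooth and $N(y)=\deg(h,B,y)$. For smooth vector fields $V$ we have $\int N\operatorname{div}V=\int_{\partial B}\langle V\circ h,D^\#h\,\nu\rangle$, where $\nu$ is the outer normal. Hence the total variation of $N$ is at most $\int_{\partial B}|D^\#h|$. As $N$ takes integer values, the sharp Sobolev inequality gives
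$$\left|\int_BJh\right|=\left|\int N\right|\leq\int|N|^{n'}\leq\left(\frac1{n\omega_n^{1/n}}\int_{\partial B}|D^\#h|\right)^{n'},$$
which is the claim. In general, (\ref{parts}) with radial $\varphi$ shows that $\int_BJh=\frac1n\int_{\partial B}\langle h,D^\#h\,\nu\rangle$ for almost every $r$. The mollifications $h_k$ converge to $h$ almost everywhere and locally boundedly, and $D^\#h_k\to D^\#h$ in $L^1_{loc}$. Along a subsequence both boundary integrals converge for almost every $r$, and the inequality passes to the limit.
\end{proof}

The second lemma describes the effect of cutting $f$ off near the singular set.

\begin{lem}\label{cut}
Let $f\in\F(U)$ have finite distortion. Let $\eta\geq0$ be Lipschitz with compact support in $U$, and let $g:\R^n\to\R^n$ be Lipschitz with compact support. Let $\kappa\geq1$ be a function in $L^{n-1}_{loc}(\R^n)$ with $\kappa\geq\kappa_f$ on the support of $\eta$. Put
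$$h=\eta f+g,\quad X=f\otimes\nabla\eta+Dg,\quad G=\kappa^{n-1}|X|^n,\quad w=\big(\eta\,(Jf)^{1/n}+G^{1/n}\big)^n.$$
Then $w\in L^1(\R^n)$, $h\in\F(\R^n)$, $\int Jh=0$, and for each $\eps\in(0,1)$ we have, almost everywhere,
\begin{equation}\label{pointwise}
|D^\#h|^{n'}\leq\kappa\,w,\qquad(1-\eps)\,w\leq Jh+C(n,\eps)\,G.
\end{equation}
\end{lem}

\begin{proof}
Since $X$ is bounded and compactly supported, $w$ is integrable. Let $f_k$ be the mollifications of $f$. The Lipschitz mappings $h_k=\eta f_k+g$ satisfy (\ref{parts}). The difference $Jh_k-\eta^nJf_k$ is a combination of minors of $Df_k$ of order at most $n-1$, whose coefficients converge boundedly almost everywhere, so it converges in $L^1$ to $Jh-\eta^nJf$. In the same way $D^\#h_k\to D^\#h$ in $L^1$. Moreover $\int\varphi\eta^nJf_k\to\int\varphi\eta^nJf$, by (\ref{parts}) for $f_k$ and for $f$. Thus $h\in\F(\R^n)$, and the choice $\varphi=1$ near the support of $h$ gives $\int Jh=0$.

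Now write $Dh=A+X$ with $A=\eta Df$, and let $u=(\det A)^{1/n}$ and $v=G^{1/n}$. If $u>0$, then $|A^{-1}|\leq\kappa^{(n-1)/n}/u$, so that $Dh=A(I+Y)$ with $|Y|\leq v/u$. We have $|(I+Y)^\#|\leq(1+|Y|)^{n-1}$ and $|\det(I+Y)-1|\leq(1+|Y|)^n-1$. Therefore
$$|D^\#h|^{n'}\leq\kappa\,(u+v)^n,\qquad Jh\geq2u^n-(u+v)^n.$$
Both inequalities remain true if $u=0$, because then $A=0$. Since $(2-\eps)(u+v)^n\leq2u^n+C(n,\eps)v^n$, we get (\ref{pointwise}).
\end{proof}

Next comes the construction of the balls (compare \cite{J,S}).

\begin{lem}\label{balls}
Let $x_1,\dots,x_m$ be distinct points and $v_1,\dots,v_m>0$. There are finite families $\B_s$, $s>0$, of pairwise disjoint closed balls such that:
\begin{enumerate}
\item Each $B\in\B_s$ has radius $s\,v(B)$, where $v(B)=\sum_{x_j\in B}v_j$.
\item Each $\overline B(x_j,sv_j)$ lies in a ball of $\B_s$.
\item If $s<t$, each ball of $\B_s$ lies in a ball of $\B_t$.
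\item Outside a finite set of values of $s$, the centers and the numbers $v(B)$ are locally constant in $s$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $s$ take the balls $\overline B(x_j,sv_j)$. Let $s$ increase, with the centers fixed and the radii proportional to $s$, until two balls touch. Two intersecting balls of radii $r$ and $r'$ are contained in a ball of radius $r+r'$. Replace them by such a ball, repeat until the family is disjoint, and resume the growth. There are at most $m-1$ replacements. Properties 1, 3 and 4 are clear. Property 2 is preserved by replacements. It is also preserved by growth, since for a ball $B$ with center $z$ it reads $|x_j-z|\leq s\,(v(B)-v_j)$.
\end{proof}

Let $U_s$ be the union of the balls of $\B_s$, and let $\sigma(x)=\inf\{s:x\in U_s\}$. For $x\in U_s$ we denote by $B_s(x)$ the ball of $\B_s$ containing $x$. If $s$ is not one of the exceptional values, then $\sigma=s$ on $\partial B$ for each $B\in\B_s$. Hence these spheres are pairwise disjoint, and they sweep out finitely many annuli. Given $\kappa$ as in Lemma \ref{cut} and $b\in(0,1)$, we define
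$$\bar\kappa(B)=\left(\fint_{\partial B}\kappa^{n-1}\right)^{1/(n-1)},\qquad\theta_s(x)=\exp\left(-nb\int_s^1\frac{dt}{t\,\bar\kappa(B_t(x))}\right)$$
for $\sigma(x)\leq s\leq1$. Our weight is
$$\Theta(x)=\theta_{\sigma(x)}(x)\quad\text{on }U_1,\qquad\Theta(x)=1\quad\text{elsewhere}.$$
If $\kappa$ is constant, this is just $\Theta=\min\{1,\sigma\}^{nb/\kappa}$.

\begin{lem}\label{weighted}
In the situation of Lemmas \ref{cut} and \ref{balls},
$$\int\Theta\,Jh\leq b\int\Theta\,w\qquad\text{and}\qquad\int\Theta\,w\leq C(n,b)\int\Theta\,G.$$
\end{lem}

\begin{proof}
By Lemma \ref{iso}, (\ref{pointwise}) and H\"older's inequality, for almost every $s$ and every $B\in\B_s$,
$$\left|\int_BJh\right|\leq|B|\left(\fint_{\partial B}(\kappa w)^{1/n'}\right)^{n'}\leq|B|\,\bar\kappa(B)\fint_{\partial B}w=\frac{s\,v(B)\,\bar\kappa(B)}n\int_{\partial B}w.$$
By property 3, $\theta_s$ has a constant value $\theta_s(B)$ on each $B\in\B_s$. Integrating $\partial_s\theta_s(x)$ from $\sigma(x)$ to $1$, we see that
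$$1-\Theta=\int_0^1\sum_{B\in\B_s}\frac{nb\,\theta_s(B)}{s\,\bar\kappa(B)}\,\chi_B\,ds.$$
As $\int Jh=0$, Fubini's theorem gives
$$\int\Theta\,Jh=-\int(1-\Theta)\,Jh\leq b\int_0^1\sum_{B\in\B_s}\left(\int_{\partial B}\theta_s(B)\,w\right)v(B)\,ds.$$
Here $\theta_s(B)=\Theta$ on $\partial B$, and $v(B)\,ds$ is the differential of the radius. The last integral is thus the integral of $\Theta w$ over a union of disjoint annuli, and the first claim follows. For the second, multiply the last inequality in (\ref{pointwise}) by $\Theta$, take $\eps=(1-b)/2$ and integrate.
\end{proof}

\begin{theo}\label{sharp}
Let $K\geq1$, $\kappa=K^{1/(n-1)}$ and $0\leq\alpha<1/n$. Let $E\subset\Omega$ be relatively closed, with
$$\dim E<\frac{n(1+\alpha\kappa)}{\kappa+n}.$$
If $f\in\Lip_\alpha(\Omega)$ is quasiregular in $\Omega\setminus E$ with $K_I\leq K$, then it extends to a quasiregular mapping of $\Omega$ with the same dilatations.
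\end{theo}

\begin{proof}
The bound in the statement is less than $1$, and it solves the equation $d=n\alpha+n(1-d)/\kappa$. We can therefore choose $d\in(\dim E,1)$ and $b\in(0,1)$ with
\begin{equation}\label{choice}
d\leq n\alpha+\frac{nb}\kappa(1-d).
\end{equation}
The first two steps use only that $\alpha<1$, $0<d\leq n-1+\alpha$ and $\H^d(E)=0$.

\emph{Step 1: cutting off.} Fix a ball $D$ with $\overline{3D}\subset\Omega$, and a Lipschitz function $0\leq\zeta\leq1$ which equals $1$ on $D$ and is supported in $2D$. Let $\delta>0$ be small. Constants will not depend on $\delta$. By compactness and Vitali's lemma, $E\cap\overline{2D}$ is covered by open balls $B_j=B(x_j,r_j)$, $1>r_1\geq\dots\geq r_m$, such that $2B_j\subset3D$, the balls $\frac13B_j$ are disjoint, and
$$\sum_jr_j^d<\delta.$$
We use a partition of unity in the manner of \cite{HP}. Take $0\leq\phi_j\leq1$ with $\phi_j=1$ on $B_j$, $\phi_j=0$ outside $2B_j$ and $|\nabla\phi_j|\leq1/r_j$. Put $\psi_1=\phi_1$ and $\psi_j=\max_{i\leq j}\phi_i-\max_{i<j}\phi_i$. Then $\psi_j\geq0$ vanishes outside $2B_j$, $|\nabla\psi_j|\leq2/r_j$, and $\psi=\sum\psi_j\leq1$ equals $1$ on $\bigcup B_j$. Let $c_j$ be a value of $f$ on $B_j$, so that $|f-c_j|\leq Cr_j^\alpha$ on $2B_j$. We apply Lemma \ref{cut} with $U=\Omega\setminus E$, the constant $\kappa$, and
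$$\eta=\zeta\,(1-\psi),\qquad g=\zeta\sum_j\psi_jc_j.$$
Then
$$X=\Big((1-\psi)f+\sum_j\psi_jc_j\Big)\otimes\nabla\zeta+\zeta\sum_j(c_j-f)\otimes\nabla\psi_j.$$
For each integer $k$, a point lies in at most $C(n)$ balls $2B_j$ with $2^{-k}<r_j\leq2^{1-k}$. Since $\alpha<1$, summing a geometric series gives
\begin{equation}\label{X}
|X|\leq C\,\chi_{2D\setminus D}+C\max_j\,r_j^{\alpha-1}\chi_{2B_j}.
\end{equation}
Note also that $w=Jf$ almost everywhere on $D\setminus\bigcup2B_j$, and that $|\bigcup2B_j|\leq C\delta$.

\emph{Step 2: it suffices to show that $Jf\in L^1(D\setminus E)$.} In that case the pointwise differential $Df$ is in $L^n(D)$, by (\ref{dil}). As $\delta\to0$, we have $h\to f$ and $Dh=\eta Df+X\to Df$ in $L^1(D)$, because $\int_D|X|\leq C\sum r_j^{n-1+\alpha}\leq C\delta$. Thus $f\in W^{1,n}(D)$. Since $|E|=0$, the bounds on the dilatations hold almost everywhere in $D$, and such a mapping has a continuous representative \cite{Re}.

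\emph{Step 3: the estimate.} Apply Lemma \ref{balls} to the points $x_j$ with $v_j=r_j^d$. By property 2, $\sigma\leq2r_j^{1-d}$ on $2B_j$, and hence $\Theta\leq Cr_j^{nb(1-d)/\kappa}$ there. From Lemma \ref{weighted}, (\ref{X}) and (\ref{choice}) we obtain
$$\int\Theta\,w\leq C+C\sum_jr_j^{n\alpha+nb(1-d)/\kappa}\leq C+C\delta.$$
On the other hand, $\Theta=1$ outside $U_1$, which is a union of balls whose radii add up to less than $\delta$. So the integral of $Jf$ over $D$, with a set of measure at most $C\delta$ removed, is bounded independently of $\delta$. Fatou's lemma gives $Jf\in L^1(D\setminus E)$.
\end{proof}

When $\alpha\geq1/n$, the sets of interest can no longer be enclosed in small disjoint balls. We then use a Whitney decomposition, which loses the isoperimetric constant but keeps the power of $K$. The following lemma is a variant of estimates of Iwaniec and Onninen \cite{IO} and of \cite{GIOV}. We denote by $M$ the uncentered Hardy--Littlewood maximal operator.

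\begin{lem}\label{level}
There is $q=q(n)\in(0,1)$ with the following property. Let $h\in W^{1,n}(\R^n,\R^n)$ and $w\in L^1(\R^n)$ have compact support, and let $|D^\#h|^{n'}\leq\kappa w$ with $\kappa$ constant. Then the sets $O_t=\{M(w^q)>t^q\}$, $t>0$, satisfy
$$\left|\int_{O_t}Jh\right|\leq C(n)\,\kappa\,t\,|O_t|.$$
\end{lem}

\begin{proof}
Let $P_r$ and $S_r$ be the operators of averaging over balls and over spheres of radius $r$. By Littman's theorem \cite{Li}, $S_1$ is bounded from $L^{(n+1)/n}$ to $L^{n+1}$. Splitting $\R^n$ into unit cubes, we see that it is also bounded from $L^p$ to $L^{n'}$ whenever $\frac{n+1}n\leq p\leq n'$. Choose $q<1$ with $qn'\geq\frac{n+1}n$ and $n(\frac1q-1)\leq\frac12$. By scaling,
\begin{equation}\label{spherical}
\|S_ru\|_{n'}^{n'}\leq C\,r^{-1/2}\,\|u\|_{qn'}^{n'},\qquad0<r\leq1.
\end{equation}
We claim that if $\varphi$ is supported in a ball $B$ of radius $r$ and has Lipschitz constant at most $1/r$, then
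\begin{equation}\label{test}
\left|\int\varphi\,Jh\right|\leq C\,|B|\left(\fint_{4B}|D^\#h|^{qn'}\right)^{1/q}.
\end{equation}
We may assume that $B$ is the unit ball and, by approximation, that $h$ is smooth. Put $\rho_k=16^{-k}$, $\varphi_0=\varphi$ and $\varphi_{k+1}=\varphi_k-P_{\rho_k}\varphi_k$. By induction, $\varphi_k$ is supported in $3B$ and has Lipschitz constant at most $2^k$, so that $\|\varphi_{k+1}\|_\infty\leq2^k\rho_k=8^{-k}$. Thus $\varphi=\sum_{k\geq0}P_{\rho_k}\varphi_k$ uniformly. By Lemma \ref{iso} we have $|P_rJh|\leq(S_r|D^\#h|)^{n'}$, and (\ref{spherical}) gives
$$\left|\int\varphi\,Jh\right|\leq\sum_k\|\varphi_k\|_\infty\int_{3B}|P_{\rho_k}Jh|\leq C\sum_k8^{-k}4^k\left(\int_{4B}|D^\#h|^{qn'}\right)^{1/q}.$$
This proves (\ref{test}).

The set $O_t$ is open and bounded. Take a Whitney partition of unity $\chi_{O_t}=\sum\tau_i$, where $\tau_i\geq0$ is supported in a ball $D_i$ and has Lipschitz constant at most $C/\operatorname{diam}D_i$, a fixed multiple of $D_i$ meets the complement of $O_t$, and $\sum|D_i|\leq C|O_t|$. Then $\fint_{4D_i}w^q\leq Ct^q$, and (\ref{test}) yields $|\int\tau_i\,Jh|\leq C\kappa t|D_i|$. It remains to sum over $i$.
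\end{proof}

\begin{theo}\label{allalpha}
There is $c(n)>0$ such that the conclusion of Theorem \ref{sharp} holds for every $\alpha\in[0,1)$, provided that
$$\H^d(E)=0,\qquad d=n\alpha+c(n)\,\frac{1-\alpha}\kappa.$$
\end{theo}

\begin{proof}
Write $d=n\alpha+n\eps(1-\alpha)$, where $\eps=c(n)/(n\kappa)$ and $c(n)\leq(1-q)/2$ is still to be chosen. Then $d\leq n-1+\alpha$, so Steps 1 and 2 above apply, and we keep their notation. We integrate over levels, as in \cite{Le,FZ}.

By (\ref{pointwise}), $w\leq2Jh+C(n)G$. Also $w\leq t$ almost everywhere outside $O_t$, and $\int Jh=0$. Hence Lemma \ref{level} and the weak type inequality for $M$ give
$$\aligned
\int_{\{w\leq t\}}w&\leq t\,|O_t|+\int_{\R^n\setminus O_t}w\leq C(n)\,\kappa\,t\,|O_t|+C(n)\int_{\{w\leq t\}}G\\
&\leq C(n)\,\kappa\,t^{1-q}\int_{\{w>t/2\}}w^q+C(n)\int_{\{w\leq t\}}G.
\endaligned$$
Fix $\lambda>0$, multiply by $\eps\lambda^\eps t^{-1-\eps}$ and integrate over $t>\lambda$. Put $\Lambda=\min\{1,\lambda/w\}^\eps$. Where $w>\lambda/2$, we have $\lambda^\eps w^q\int_\lambda^{2w}t^{-q-\eps}dt\leq C(n)\Lambda w$. Therefore
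$$\int\Lambda\,w\leq C(n)\,\kappa\,\eps\int\Lambda\,w+C(n)\int\Lambda\,G.$$
We choose $c(n)$ so that $C(n)\kappa\eps\leq\frac12$. As $G\leq w$, we have $\Lambda G\leq\min\{G,\lambda^\eps G^{1-\eps}\}$, and by (\ref{X})
$$\int\Lambda\,w\leq C+C\lambda^\eps\sum_jr_j^{\,n-n(1-\alpha)(1-\eps)}\leq C+C\lambda^\eps\delta,$$
with $C$ independent of $\lambda$ and $\delta$. Letting $\delta\to0$, we get $\int_{D\cap\{Jf\leq\lambda\}}Jf\leq C$. Now let $\lambda\to\infty$.
\end{proof}

Theorems \ref{sharp} and \ref{allalpha} together give the lower bounds in (\ref{main}) and (\ref{order}) for all $\alpha\in[0,1)$.

We now allow the dilatation to be unbounded. Let $\A:[1,\infty)\to(0,\infty)$ be a $C^1$ function such that
$$t\,\A'(t)\geq c_0\,\A(t)\quad\text{for some }c_0>0,\qquad\int_1^\infty\frac{\A(t)}{t^2}\,dt=\infty.$$
Define $k(r)$ by $\exp\A(k(r))=r^{-n}$ when $r\leq e^{-\A(1)/n}$, and $k(r)=1$ otherwise. The relevant gauge is
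$$\gamma(r)=\exp\left(-n\int_r^1\frac{dt}{t\,k(t)}\right).$$
It is increasing and doubling. The substitution $u=k(t)$ turns $n\,dt/(t\,k(t))$ into $-\A'(u)\,du/u$, so $\gamma(0+)=0$. Since $k(0+)=\infty$, for each $\eps>0$ there is $c_\eps>0$ with
\begin{equation}\label{slow}
\gamma(r)\geq c_\eps\,r^\eps,\qquad0<r\leq1.
\end{equation}
In the next theorem we assume the integration by parts formula (\ref{parts}) away from $E$. This is automatic if $f\in W^{1,n}_{loc}(\Omega\setminus E)$; for weaker sufficient conditions see \cite{GIOV,IKO}.

\begin{theo}\label{finite}
Let $E\subset\Omega$ be relatively closed, with $\H^{\gamma^\beta}(E)=0$ for some $\beta\in(0,1)$. Let $f\in\F(\Omega\setminus E)$ be a bounded mapping of finite distortion such that
$$\exp\A\big(K_I^{1/(n-1)}\big)\in L^1(\Omega\setminus E).$$
Then $f$ is a mapping of finite distortion in $\Omega$, and $f\in W^{1,p}_{loc}(\Omega)$ for all $p<n$.
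\end{theo}

\begin{proof}
Take $D$ and $\zeta$ as in Step 1, and $b=\beta^{1/3}$. Let $\kappa=\kappa_f$ and $W=\exp\A(\kappa_f)$ on $3D\setminus E$, and let $\kappa=1$, $W=0$ elsewhere. Since $\A(t)\geq\A(1)t^{c_0}$, every power of $\kappa$ is locally integrable.

We first estimate $\bar\kappa$. Consider balls $B^t$, $t_1<t<t_2\leq1$, of radii $\rho(t)\geq t$. Suppose that, outside a finite set of values of $t$, the center and the quotient $\rho(t)/t$ are locally constant and the spheres $\partial B^t$ are disjoint. We claim that
\begin{equation}\label{means}
n\int_{t_1}^{t_2}\frac{dt}{t\,\bar\kappa(B^t)}\geq b\,\log\frac{\gamma(t_2)}{\gamma(t_1)}-C_1,
\end{equation}
with $C_1$ independent of the family. Indeed, $u^{1-n}\exp\A(u)$ is increasing for large $u$. Hence there is $t_*>0$ such that
$$\kappa^{n-1}\leq k(t)^{n-1}\,(1+t^nW)\qquad\text{for }t\leq t_*.$$
Moreover, in polar coordinates,
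$$\int_{t_1}^{t_2}\left(t^n\fint_{\partial B^t}W\right)\frac{dt}t\leq\frac1{n\omega_n}\int W.$$
By Chebyshev's inequality, $\bar\kappa(B^t)\leq k(t)/b$ outside a set of values of $t$ whose $dt/t$-measure is bounded by a constant. As $k\geq1$, (\ref{means}) follows.

Cover $E\cap\overline{2D}$ by finitely many open balls $B(x_j,r_j)$, with distinct centers in that set, so that the numbers $v_j=\gamma(r_j)$ satisfy
$$\sum_jv_j\leq\sum_jv_j^\beta<\delta.$$
Fix $L>1$ with $b\log L-C_1\geq n$, and define $R_j$ by $\gamma(R_j)=Lv_j$. This is possible if $\delta$ is small, and then $R_j\leq Cv_j^2<v_j$ by (\ref{slow}). Put
$$I_j(r)=\int_r^{R_j}\frac{dt}{t\,\bar\kappa(B(x_j,t))}.$$
By (\ref{means}), $I_j(r_j)\geq1$. Let $\phi_j$ be $1$ on $B(x_j,r_j)$, $0$ outside $B(x_j,R_j)$, and $I_j(|x-x_j|)/I_j(r_j)$ in between. It is Lipschitz, and
$$\int\kappa^{n-1}|\nabla\phi_j|^n=n\omega_n\,I_j(r_j)^{1-n}\leq n\omega_n.$$
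We apply Lemma \ref{cut} with $\eta=\zeta\,(1-\max_j\phi_j)$ and $g=0$. Then
$$G\leq C\,\kappa^{n-1}\chi_{2D}+C\sum_j\kappa^{n-1}|\nabla\phi_j|^n.$$
Next we apply Lemma \ref{balls} to the $x_j$ and $v_j$. If $x\in B(x_j,R_j)$, then $x\in B_s(x_j)$ for $s\geq R_j/v_j$. The balls $B^t=B_{t/v_j}(x_j)$, $R_j<t<v_j$, are admissible in (\ref{means}). Using also (\ref{slow}) with $\eps=1-b$, we get
$$\Theta(x)\leq C\left(\frac{\gamma(R_j)}{\gamma(v_j)}\right)^{b^2}\leq C\,v_j^{b^3}=C\,v_j^\beta.$$
Lemma \ref{weighted} now gives $\int\Theta w\leq C+C\delta$. On $D\setminus U_1$ we have $\Theta w=Jf$, and $|U_1|\leq C\delta^n$. So $Jf\in L^1(D\setminus E)$, by Fatou's lemma. By (\ref{dil}) and H\"older's inequality, $Df\in L^p(D\setminus E)$ for all $p<n$. Finally, $\dim E=0$ by (\ref{slow}). Hence almost every line parallel to a coordinate axis misses $E$, and $f\in W^{1,p}(D)$.
\end{proof}

\section{Nonremovable sets}

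Our examples are built from the radial mappings $x|x|^{-1-1/\kappa}$ of Iwaniec and Martin \cite{IM}. Hencl and Zhang \cite{HZ} iterate truncations of these mappings over exact packings by balls, and obtain continuous weakly quasiregular mappings. We use instead finitely many cubes at each stage, so that the limit is locally Lipschitz outside a small Cantor set.

\begin{theo}\label{examples}
\begin{enumerate}
\item There is $K_0(n)$ with the following property. If $K\geq K_0(n)$, $\kappa=K^{1/(n-1)}$, $\alpha\in[0,1)$ and $d>\frac{n(1+\alpha\kappa)}{\kappa+1}$, then some compact set of dimension less than $d$ is not removable for $K$-quasiregular mappings in $\Lip_\alpha$.
\item For every $\beta>1$ there are an open cube $\Omega$, a compact set $E\subset\Omega$ with $\H^{\gamma^\beta}(E)=0$, and a bounded continuous $f:\Omega\to\R^n$ which is locally Lipschitz and of finite distortion in $\Omega\setminus E$, such that $\exp\A(K_I^{1/(n-1)})\in L^1(\Omega)$ but $Jf\notin L^1_{loc}(\Omega)$.
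\end{enumerate}
\end{theo}

\begin{proof}
We construct mappings with negative Jacobian, which are to be composed with a reflection at the end. Put $c=4\sqrt n$ and $Q(\ell)=[-\ell,\ell]^n$. For a unit vector $\xi$ let $\rho(\xi)=1/\max_i|\xi_i|\in[1,\sqrt n]$, so that $\partial Q(\ell)$ consists of the points $\ell\rho(\xi)\xi$.

Let $0<\delta<\ell/2$, and let $\Phi>0$ be a $C^1$ function on $[\delta,\ell/2]$ with $a(r)=-r\Phi'(r)/\Phi(r)\in(0,1]$. Put $T=\Phi(\delta)/\Phi(\ell/2)>1$ and $\ell'=2\delta/c$. We define a Lipschitz mapping $F(r\xi)=R(r,\xi)\,\xi$ of $Q(\ell)$ by
$$R(r,\xi)=\begin{cases}cT\ell\,r/\ell'&\text{if }r\leq\ell'\rho(\xi),\\ \frac c2\,\ell\,\Phi(r)/\Phi(\ell/2)&\text{if }\delta\leq r\leq\ell/2,\\ r&\text{if }r=\ell\rho(\xi),\end{cases}$$
with $R$ affine in $r$ on the two remaining intervals. Then $F$ is the identity on $\partial Q(\ell)$ and dilates $Q(\ell')$ onto $Q(cT\ell)$. Between these two boundaries $R$ decreases in $r$. So $F$ maps the shell between $\partial Q(\ell')$ and $\partial Q(\ell)$ bijectively, with negative Jacobian, onto the shell between $\partial Q(\ell)$ and $\partial Q(cT\ell)$.

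In the round annulus $\delta<r<\ell/2$, the singular values of $DF$ are proportional to $1,\dots,1,a(r)$. Thus
\begin{equation}\label{radial}
K_I^{1/(n-1)}=H=K_O=1/a(r)
\end{equation}
there. On each of the two other parts of the shell, $F$ is a fixed bilipschitz mapping, up to dilations of the domain and of the target. Its dilatations there are therefore bounded by a constant $K_0(n)$.

Fix an integer $N$ and $T>1$ with $\nu=cT/N<1$. Let $f_0$ be the identity on a cube $Q_0=Q(L_0)$, with interior $\Omega$. At stage $i$ we have $N^{ni}$ disjoint cubes of side $2L_i$, each of which $f_i$ maps by a dilation and a translation onto a cube of side $2\nu^iL_0$. Divide each of them into $N^n$ equal cubes. On each of these, precompose $f_i$ with a translated copy of $F$, where $\ell=L_i/N$ and $\delta$ is determined by $T$. Elsewhere leave $f_i$ unchanged. This defines a Lipschitz mapping $f_{i+1}$, and the cubes of the next stage, with $L_{i+1}=\ell'$.

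Since $|f_{i+1}-f_i|\leq C\nu^i$, the $f_i$ converge uniformly to a continuous mapping $f$. The cubes shrink to a Cantor set $E\subset\Omega$. Near each point of $\Omega\setminus E$, $f$ coincides with some $f_i$ and has negative Jacobian almost everywhere. The integral of $|Jf|$ over the shells added at stage $i$ is
$$|Q_0|\,(cT)^{ni}\big((cT)^n-1\big).$$
Hence $Jf\notin L^1_{loc}(\Omega)$. It remains to choose $\Phi$, $N$ and $T$.

For the first assertion we may assume that $\alpha>0$, since the case $\alpha=0$ follows by taking $\alpha$ small. Let $\Phi(r)=r^{-1/\kappa}$. By (\ref{radial}), the reflected mapping is $K$-quasiregular in $\Omega\setminus E$. We have $L_i=\lambda^iL_0$, where $\lambda=1/(cNT^\kappa)$. For large $N$ define $T$ by
$$T^{1+\alpha\kappa}=c^{-1-\alpha}N^{1-\alpha},$$
which says that $\nu=\lambda^\alpha$. Then $|f-f_i|\leq C\lambda^{\alpha i}$ and $|Df_i|\leq C\lambda^{(\alpha-1)i}$. Choosing $i$ with $\lambda^i$ comparable to $|x-y|$, we get $|f(x)-f(y)|\leq C|x-y|^\alpha$. Finally,
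$$\dim E\leq\frac{n\log N}{\log(cNT^\kappa)}\longrightarrow\frac{n(1+\alpha\kappa)}{\kappa+1}\qquad\text{as }N\to\infty.$$

For the second assertion take $b\in(1,\beta)$ and $\Phi=\gamma^{-b/n}$. Then $a(r)=b/k(r)$, which is at most $1$ if $L_0$ is small. Let $T=N/(2c)$, with $N$ so large that $T^{\beta/b}>N$. The radii $\delta$ exist because $\gamma(0+)=0$. We have $\gamma(L_{i+1})\leq T^{-n/b}\gamma(L_i)$, so $N^{ni}\gamma(L_i)^\beta$ tends to $0$ geometrically. Thus $\H^{\gamma^\beta}(E)=0$, and by (\ref{slow})
$$\sum_iN^{ni}L_i^\tau<\infty\qquad\text{for every }\tau>0.$$
In the round annuli $K_I^{1/(n-1)}=k(r)/b$, and $\A(k(r)/b)\leq b^{-c_0}\A(k(r))$. So $\exp\A(K_I^{1/(n-1)})\leq r^{\tau-n}$ there, with $\tau=n(1-b^{-c_0})>0$. Each of the $N^{n(i+1)}$ annuli added at stage $i$ therefore contributes at most $CL_i^\tau$ to the integral, and these contributions have a finite sum. Outside the annuli the dilatation is bounded.
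\end{proof}

This proves the upper bounds in (\ref{main}) and (\ref{order}). By (\ref{dil}) and (\ref{radial}), both pairs of inequalities remain true for the class of mappings with linear dilatation at most $\kappa$, the upper bounds now for $\kappa\geq K_0(n)$.

For $\A(t)=pt$ the gauge $\gamma(r)$ is comparable to $(\log\frac1r)^{-p}$ near $0$, and for $\A(t)=pt/\log(e+t)$ it is comparable to $(\log\log\frac1r)^{-p}$. Theorems \ref{finite} and \ref{examples} then give the following.

\begin{coro}\label{logs}
Let $p>0$, and consider bounded mappings $f\in\F(\Omega\setminus E)$ of finite distortion with $\exp(p\,\kappa_f)\in L^1(\Omega\setminus E)$. Relatively closed sets of zero Hausdorff measure for the gauge $(\log\frac1r)^{-s}$ are removable for these mappings if $0<s<p$, and need not be if $s>p$. If instead $\exp\big(p\,\kappa_f/\log(e+\kappa_f)\big)$ is integrable, the same holds for the gauges $(\log\log\frac1r)^{-s}$.
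\end{coro}

\begin{thebibliography}{ACMOU}
\small
\bibitem[AAB]{AAB} A. Agazzi, K. Astala, R. Ba\~nuelos et al., \emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.
\bibitem[A]{A} K. Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. 173 (1994).
\bibitem[ACMOU]{ACMOU} K. Astala, A. Clop, J. Mateu, J. Orobitg, I. Uriarte-Tuero, \emph{Distortion of Hausdorff measures and improved Painlev\'e removability for quasiregular mappings}, Duke Math. J. 141 (2008).
\bibitem[AIKM]{AIKM} K. Astala, T. Iwaniec, P. Koskela, G. Martin, \emph{Mappings of BMO-bounded distortion}, Math. Ann. 317 (2000).
\bibitem[C1]{C1} A. Clop, \emph{Removable singularities for H\"older continuous quasiregular mappings in the plane}, Ann. Acad. Sci. Fenn. Math. 32 (2007).
\bibitem[C2]{C2} A. Clop, \emph{Nonremovable sets for H\"older continuous quasiregular mappings in the plane}, Michigan Math. J. 55 (2007).
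\bibitem[CU]{CU} A. Clop, I. Uriarte-Tuero, \emph{Sharp nonremovability examples for H\"older continuous quasiregular mappings in the plane}, arXiv:0710.0234.
\bibitem[Do]{Do} E. P. Dolzhenko, \emph{On the removal of singularities of analytic functions}, Uspekhi Mat. Nauk 18 (1963).
\bibitem[FKZ]{FKZ} D. Faraco, P. Koskela, X. Zhong, \emph{Mappings of finite distortion: the degree of regularity}, Adv. Math. 190 (2005).
\bibitem[FZ]{FZ} D. Faraco, X. Zhong, \emph{A short proof of the self-improving regularity of quasiregular mappings}, Proc. Amer. Math. Soc. 134 (2006).
\bibitem[GIOV]{GIOV} F. Giannetti, T. Iwaniec, J. Onninen, A. Verde, \emph{Estimates of Jacobians by subdeterminants}, J. Geom. Anal. 12 (2002).
\bibitem[HP]{HP} R. Harvey, J. Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. 125 (1970).
\bibitem[HZ]{HZ} S. Hencl, Y. R.-Y. Zhang, \emph{Bounded continuous weak quasiregular mappings that fail to be quasiregular}, arXiv:2605.01535.
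\bibitem[I]{I} T. Iwaniec, \emph{$p$-harmonic tensors and quasiregular mappings}, Ann. of Math. 136 (1992).
\bibitem[IKO]{IKO} T. Iwaniec, P. Koskela, J. Onninen, \emph{Mappings of finite distortion: compactness}, Ann. Acad. Sci. Fenn. Math. 27 (2002).
\bibitem[IM]{IM} T. Iwaniec, G. Martin, \emph{Quasiregular mappings in even dimensions}, Acta Math. 170 (1993).
\bibitem[IO]{IO} T. Iwaniec, J. Onninen, \emph{$\mathcal H^1$-estimates of Jacobians by subdeterminants}, Math. Ann. 324 (2002).
\bibitem[JV]{JV} P. J\"arvi, M. Vuorinen, \emph{Self-similar Cantor sets and quasiregular mappings}, J. Reine Angew. Math. 424 (1992).
\bibitem[J]{J} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg--Landau functionals}, SIAM J. Math. Anal. 30 (1999).
\bibitem[KZ]{KZ} T. Kilpel\"ainen, X. Zhong, \emph{Removable sets for continuous solutions of quasilinear elliptic equations}, Proc. Amer. Math. Soc. 130 (2002).
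\bibitem[KM]{KM} P. Koskela, O. Martio, \emph{Removability theorems for quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. 15 (1990).
\bibitem[KR]{KR} P. Koskela, K. Rajala, \emph{Mappings of finite distortion: removable singularities}, Israel J. Math. 136 (2003).
\bibitem[Le]{Le} J. L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations 18 (1993).
\bibitem[Li]{Li} W. Littman, \emph{$L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. 23, Amer. Math. Soc., 1973.
\bibitem[Ra]{Ra} K. Rajala, \emph{Mappings of finite distortion: removability of Cantor sets}, Ann. Acad. Sci. Fenn. Math. 29 (2004).
\bibitem[Re]{Re} Yu. G. Reshetnyak, \emph{Space mappings with bounded distortion}, Amer. Math. Soc., 1989.
\bibitem[Ri]{Ri} S. Rickman, \emph{Nonremovable Cantor sets for bounded quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. 20 (1995).
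\bibitem[S]{S} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998).
\end{thebibliography}

\end{document}
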